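\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\C P}
\def\RP{\R P}
\def\cd{\mathcal{D}}
\def\ce{\mathcal{E}}
\def\cm{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cs{\mathcal{S}}
\def\bJ{\mathbf{J}}
\def\ev{\operatorname{ev}}
\def\pt{\mathrm{pt}}
\def\pp{\partial}

\begin{document}

\title{Monotone Lagrangians in Fano manifolds and simplicial volume}
\author{Claude}
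\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every monotone spin Lagrangian in a Fano manifold, of any dimension, has vanishing simplicial volume. More precisely, the Maslov two disks single out a virtually abelian normal subgroup of the fundamental group, and the fundamental class vanishes in the rational homology of the quotient group. No assumption is made on the homotopy type of the Lagrangian. In dimension three it follows that an orientable monotone Lagrangian is either an aspherical Seifert manifold or a connected sum of spherical space forms and copies of $S^1\times S^2$. The results apply to the real loci of real Fano varieties. The proof sends a moduli space of holomorphic disks to a classifying space by taking the barycentre of each boundary circle. A separate argument gives the same conclusions for displaceable monotone Lagrangians.
\end{abstract}

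\section{Introduction}

Brendel and Piccirilli~\cite{BP2} study monotone Lagrangians of three topological types in the quadric $Q^3$: a sphere, a copy of $S^1\times S^2$, and tori. One of their main tools is the count of Maslov two disks. In this paper we ask which manifolds can occur at all as monotone Lagrangians in $Q^3$, or in any other Fano manifold. We show that the same count leads to an obstruction which is valid in all dimensions.

\subsection{Setup}
Let $L$ be a closed connected Lagrangian in a symplectic manifold $(X,\omega)$ of dimension $2n$. It is \emph{monotone} if $\omega$ is a positive multiple of the Maslov class $\mu$ on $\pi_2(X,L)$. For us \emph{spin} includes \emph{oriented}, so the minimal Maslov number $N_L$ of a spin Lagrangian is even.

Let $L$ be monotone and spin. For $\gamma\in\pi_1(L)\setminus\{1\}$, let $W_\gamma\in\Z$ be the signed count of Maslov two disks through the base point with boundary in the class $\gamma$. If $L$ is a torus, these are the coefficients of its superpotential. We set
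\[
K_L=\langle\,\gamma\mid W_\gamma\neq0\,\rangle\subset\pi_1(L),\qquad \Gamma_L=\pi_1(L)/K_L .
\]
The subgroup $K_L$ is normal, finitely generated and virtually abelian, and it is trivial if $N_L>2$; see Lemma~\ref{lem:K}. We write $f\colon L\to B\Gamma_L$ for the classifying map.

We say that a closed monotone symplectic manifold has \emph{property} (U) if
\begin{equation}\label{eq:U}
\langle\pt,z\rangle_d\neq0\qquad\text{for some $d\geqslant2$ and some $z\in H^{2d-2}(X;\Q)$.}
\end{equation}
Here $\langle\pt,z\rangle_d$ is the genus zero two-point Gromov--Witten invariant, summed over all classes of Chern number $d$. An equivalent condition is that $c_1\star[\pt]\neq0$ in quantum cohomology. Every Fano manifold with a monotone K\"ahler form has property (U); see Lemma~\ref{lem:Fano}.

\subsection{Main results}
Our first result says that, after dividing by $K_L$, the fundamental group no longer detects the fundamental class. We denote Gromov's simplicial volume by $\|L\|$.

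\begin{TheoremA}\label{thm:A}
Let $X$ be a Fano manifold, or any closed monotone symplectic manifold with property {\rm(U)}. Every monotone spin Lagrangian $L\subset X$ satisfies
\[
f_*[L]=0\in H_n(\Gamma_L;\Q).
\]
In particular, $\|L\|=0$.
\end{TheoremA}

Thus $L$ admits no map of nonzero degree to a negatively curved manifold, or to a locally symmetric space of noncompact type. It also follows that $N_L=2$ as soon as $L$ is rationally essential, meaning that $[L]$ is nonzero in $H_n(\pi_1(L);\Q)$. This is the conclusion of Audin's conjecture, for monotone Lagrangians and for a much larger class than tori. See Corollary~\ref{cor:top}.

Orientable three-manifolds are spin, and in this dimension Theorem~\ref{thm:A} controls the whole prime decomposition.

\begin{TheoremA}\label{thm:B}
Let $L$ be an orientable monotone Lagrangian in a Fano threefold, or in any closed monotone six-manifold with property {\rm(U)}. Then exactly one of the following holds:
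\begin{enumerate}
\item $L$ is a connected sum of spherical space forms and copies of $S^1\times S^2$;
\item $L$ is aspherical and Seifert fibred, and $N_L=2$.
\end{enumerate}
\end{TheoremA}

The manifolds in (1) are exactly the closed orientable three-manifolds which carry a metric of positive scalar curvature. In $Q^3$, the sphere and the copy of $S^1\times S^2$ from~\cite{BP2} belong to the first case and the tori belong to the second. Real loci of real Fano varieties are monotone, so both theorems apply to them; see Corollary~\ref{cor:real}.

Our third result needs no rational curves. It covers all monotone spin Lagrangians in $\C^n$, and it gives information in lower degrees as well.

\begin{TheoremA}\label{thm:C}
Let $X$ be closed or convex at infinity, and let $L\subset X$ be a monotone spin Lagrangian with $HF^*(L;\Q)=0$, for example a displaceable one. Then
\[
f^*\colon H^k(\Gamma_L;\Q)\longrightarrow H^k(L;\Q)
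\]
vanishes for all $k>n+1-N_L$. In particular, $f_*[L]=0$ and $\|L\|=0$.
\end{TheoremA}

These statements fail if one drops monotonicity or orientability; see Remark~\ref{rk:sharp}. For Lagrangians which are not monotone, our proof produces holomorphic disks of nonpositive Maslov index; see Proposition~\ref{prop:nonmon}.

\subsection{Comparison to previous work}
Viterbo and Eliashberg proved that a uniruled manifold of complex dimension at least three contains no negatively curved Lagrangian; see \cite[Theorem~1.7.5]{EGH} and~\cite{Kha}. Mangolte and Welschinger~\cite{MW} showed that a torus bundle with Sol geometry cannot be monotone in a uniruled six-manifold. Both proofs use the closed geodesics of a special metric, and the first does not need monotonicity. For real threefolds, Koll\'ar obtained strong restrictions from the minimal model program, up to finitely many unspecified exceptions coming from Fano threefolds~\cite{Kol98b}.

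A second line of work starts from Fukaya's theorem on aspherical spin Lagrangians in $\C^n$, which produces a Maslov two class whose centralizer has finite index~\cite{Fuk,Iri}. In the monotone case, Damian~\cite{Dam12,Dam15} replaced asphericity by vanishing conditions on the homology of the universal cover. Under such conditions $L$ is dominated by a moduli space of disks with a circle action, and Evans and K\k{e}dra~\cite{EK} used this to restrict its topology. Their work is the closest precedent for a statement about simplicial volume. These papers also show that orientable monotone Lagrangians in $\C^3$ are products $S^1\times\Sigma_g$. For tori in closed manifolds, see Cieliebak--Mohnke~\cite{CM} and Tonkonog~\cite{Ton}.

Each of these general results assumes something about the geometry of $L$ or the homology of its universal cover, or is special to dimension three. To our knowledge, Theorems~\ref{thm:A} and~\ref{thm:C} are new even for $X=\CP^n$ and $X=\C^n$, respectively.

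Several ingredients of the proof are borrowed. The conjugation invariance of $W_\gamma$ is the mechanism used by Fukaya and Damian. The fact that spheres touching $L$ form a boundary face of a moduli space of disks comes from Fukaya--Oh--Ohta--Ono~\cite{FOOO}. The link between rational essentiality and the circle action on contractible loops appears, for cotangent bundles, in Frauenfelder--Pajitnov~\cite{FP} and Zhou~\cite{Zho}. Barycentres are a classical way of mapping to an aspherical space; compare~\cite{Gro,BCG}. The new step is to take barycentres with respect to the \emph{harmonic measure} of a holomorphic disk. This measure gives zero weight to bubbles, which makes almost all boundary strata of the moduli space invisible.

\subsection{Outline and conventions}
Section~\ref{sec:potential} defines $K_L$ and proves Theorem~\ref{thm:C}. Section~\ref{sec:bary} constructs the barycentre map and proves Theorem~\ref{thm:A}. The statements about simplicial volume are deduced in Section~\ref{sec:top}, along with Theorem~\ref{thm:B}. Section~\ref{sec:bary} uses only \S\ref{ssec:K} from the preceding section.

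Almost complex structures are compatible with $\omega$, and $D\subset\C$ is the closed unit disk. Moduli spaces of disks are oriented by the spin structure, as in \cite[Chapter~8]{FOOO}. We use classical transversality throughout. We abbreviate $\pi=\pi_1(L)$ and $\Gamma=\Gamma_L$.

\section{The disk potential and the fundamental group}\label{sec:potential}

In this section $L$ is monotone and spin, and $X$ is closed or convex at infinity.

\subsection{The subgroup generated by Maslov two disks}\label{ssec:K}
By Lazzarini~\cite{Laz}, the homology class of a nonconstant holomorphic disk is a sum of classes of simple holomorphic disks. Hence Maslov two disks are simple, and they are regular for a generic almost complex structure $J$.

Let $\cd$ be the moduli space of Maslov two $J$-holomorphic disks with one boundary marked point whose boundary is \emph{not contractible} in $L$. This is an oriented $n$-manifold with an evaluation map $\ev\colon\cd\to L$. It is compact. Indeed, the only possible degeneration of a Maslov two disk is a constant disk with a sphere attached, and such a curve has contractible boundary.

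Let $\ce\to L$ be the covering whose fibre over $p$ is $\pi_1(L,p)$. Its components correspond to the conjugacy classes of $\pi$, and a component is compact if and only if its conjugacy class is finite. The based homotopy class of the boundary lifts $\ev$ to a map $\cd\to\ce$.

\begin{definition}
For $\gamma\neq1$, let $W_\gamma$ be the degree of $\cd\to\ce$ over the component containing $\gamma$. Let $K_L$ be the subgroup generated by $S=\{\gamma\neq1\mid W_\gamma\neq0\}$.
\end{definition}

The usual cobordism argument shows that $W_\gamma$ is independent of $J$.

\begin{lemma}\label{lem:K}
The subgroup $K_L$ is normal and finitely generated, and its centralizer has finite index in $\pi$. In particular, $K_L$ is virtually abelian and its elements have finite conjugacy classes. It is trivial if $N_L>2$.
\end{lemma}

\begin{proof}
Since $\cd$ is compact, it meets finitely many components of $\ce$, and it has degree zero over the noncompact ones. Thus $S$ is a finite union of finite conjugacy classes. The kernel of the conjugation action of $\pi$ on $S$ has finite index and centralizes $K_L$. If $N_L>2$, then $\cd$ is empty.
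\end{proof}

Apart from this lemma, we only need the following consequence of the definition:
\begin{equation}\label{eq:scalar}
W_\gamma=0\quad\text{for every $\gamma\in\pi$ with nontrivial image in $\Gamma$.}
\end{equation}

\subsection{Lagrangians with vanishing Floer cohomology}
We use the pearl complex of Biran and Cornea~\cite{BC07,BC12} with local coefficients; compare \cite{Dam12} and \cite[\S2.4]{Kon}. Choose a Morse function on $L$ with a single local minimum, and let $t$ be a variable of degree $N_L$. A $\Q[\Gamma]$-module $M$ defines a local system on $L$. Set
\[
C(M)=\bigoplus_{x\ \mathrm{critical}}M_x\otimes\Q[t].
\]
A rigid pearly trajectory determines a path in $L$, which follows the flow lines and the lower boundary arc of each disk. The differential $\pp$ is the signed sum of the parallel transports along these paths, each multiplied by $t^{\mu/N_L}$.

In the proof that $\pp^2=0$, all ends of the one-dimensional moduli spaces cancel as usual, except for those at which a Maslov two disk bubbles off on the lower or on the upper side. These give
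\[
\pp^2=\pm\,t\sum_{\gamma\neq1}W_\gamma\,(\gamma-1).
\]
This operator is zero by \eqref{eq:scalar}. Hence $C(M)$ is a $\Z$-graded cochain complex. It has three evident properties:
\begin{itemize}
\item the functor $M\mapsto C(M)$ is exact;
\item the quotient $C(M)/tC(M)$ is the Morse complex computing $H^*(L;M)$;
\item the complex $C(\Q)[t^{-1}]$ computes $HF^*(L;\Q)$.
\end{itemize}

\begin{proposition}\label{prop:survive}
For every $c\in H^k(\Gamma;\Q)$ there is a cocycle $\widehat c\in C^k(\Q)$ whose reduction modulo $t$ represents $f^*c$.
\end{proposition}

\begin{proof}
The minimum is a cocycle $1\in C^0(\Q)$, since it is a Morse cocycle and the other terms of its differential would have negative Morse index. This settles $k=0$. For $k>0$, represent $c\in\operatorname{Ext}^k_{\Q[\Gamma]}(\Q,\Q)$ by an exact sequence of $\Q[\Gamma]$-modules
\[
0\to\Q\to M_1\to\dots\to M_k\to\Q\to0 .
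\]
Split it into $k$ short exact sequences and apply $C$. The composition of the $k$ connecting homomorphisms is a map $H^0(C(\Q))\to H^k(C(\Q))$. Reduction modulo $t$ intertwines it with the corresponding composition $H^0(L;\Q)\to H^k(L;\Q)$, which sends $1$ to $\pm f^*c$. Take for $\widehat c$ a representative of the image of $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $c\in H^k(\Gamma;\Q)$ with $k>n+1-N_L$. Since $HF^*(L;\Q)=0$, we have $t^j\widehat c=\pp y$ for some $j\geqslant0$ and some homogeneous $y=\sum_it^iy_i$. The Morse cochain $y_i$ has degree $k-1+(j-i)N_L$. For $i<j$ this exceeds $n$, so $y_i=0$. Hence $y$ is divisible by $t^j$ and $\widehat c$ is exact in $C(\Q)$. Reducing modulo $t$ gives $f^*c=0$. Since $N_L\geqslant2$, the case $k=n$ is included, and so $f_*[L]=0$. The statement about $\|L\|$ follows from Lemma~\ref{lem:norm} below.
\end{proof}

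\section{Barycentres of holomorphic disks}\label{sec:bary}

In this section $X$ is closed and $L$ is monotone and spin.

\subsection{Rational curves in Fano manifolds}
The following is a form of the theorem of Koll\'ar~\cite{Kol98a} and Ruan~\cite{Rua} that uniruledness is detected by Gromov--Witten invariants. We recall the proof, since we need an invariant with only two insertions.

\begin{lemma}\label{lem:Fano}
Fano manifolds have property {\rm(U)}.
\end{lemma}

\begin{proof}
We use three facts from \cite[Chapters II and V]{Kol96}. There is a rational curve through every point of $X$. All rational curves through a very general point $x$ are free. A positive-dimensional family of rational curves through two fixed points degenerates to a reducible or nonreduced cycle.

Let $d$ be the smallest anticanonical degree of a rational curve through $x$. Freeness gives $d\geqslant2$. Consider the genus zero two-pointed stable maps of degree $d$ which send the first marked point to $x$. Since $-K_X$ is ample and $d$ is minimal, each of them has a single nonconstant component, which is free and birational onto its image. Their moduli space is therefore nonempty, compact and unobstructed, of complex dimension $d-1$. By the third fact and the minimality of $d$, evaluation at the second marked point is finite over $X\setminus\{x\}$. It is thus generically finite on every component, and $\langle\pt,c_1^{d-1}\rangle_d>0$.
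\end{proof}

From now on we fix $d$ and $z$ as in \eqref{eq:U}. By Thom's theorem~\cite{Tho}, a nonzero multiple of any rational cohomology class of a compact manifold is dual to a cooriented submanifold. After rescaling $z$, we can thus assume that it is dual to a closed oriented submanifold $Z\subset X$ of codimension $2d-2$ which is transverse to $L$.

Fix a generic almost complex structure $J_0$. For $j\geqslant1$, let $\cs_{j,e}$ be the moduli space of chains of $j$ simple $J_0$-holomorphic spheres with distinct images and total Chern number $e$. Each sphere has two distinct special points. Consecutive spheres are joined at special points, and the last special point of the chain maps to $Z$. Let $\ev\colon\cs_{j,e}\to X$ be evaluation at the first special point, and set $\cs_{0,0}=Z$. By \cite[Chapter~6]{MS}, we can assume that $\ev$ is transverse to $L$ and that $\cs_{j,e}$ is a manifold with
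\[
\dim\cs_{j,e}=2n+2e-2j-2d+2 .
\]
The map $\ev\colon\cs_{1,d}\to X$ is a pseudocycle of degree $\langle\pt,z\rangle_d$. Its limit set is covered by the images of the other $\cs_{j,e}$ with $e\leqslant d$.

\subsection{Rotation invariant perturbations}
The argument relies on the rotation symmetry of the disk, so we have to achieve transversality without breaking it. Let $J_1$ be the almost complex structure used to define $\cd$. Consider a path $\bJ=(J_r)_{r\in[0,1]}$ which equals $J_0$ for $r\leqslant\frac14$ and $J_1$ for $r\geqslant\frac34$. A \emph{$\bJ$-disk} is a map $u\colon(D,\pp D)\to(X,L)$ such that
\[
du(\zeta)\circ i=J_{|\zeta|}(u(\zeta))\circ du(\zeta)\qquad\text{for all }\zeta\in D .
\]
The circle acts on $\bJ$-disks by rotating the domain. The stabilizer of a nonconstant $\bJ$-disk is a finite cyclic group $\Z_k$. In that case $u(\zeta)=v(\zeta^k)$, where $v$ is a disk for the path $(J_{r^{1/k}})_r$ and has trivial stabilizer.

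The next lemma adapts an argument of Floer, Hofer and Salamon~\cite{FHS}.

\begin{lemma}\label{lem:inj}
Let $u$ be a nonconstant $\bJ$-disk with trivial stabilizer. There is an open dense set of points $\zeta\in D$ such that $du(\zeta)\neq0$ and $u(\zeta')\neq u(\zeta)$ for all $\zeta'\neq\zeta$ with $|\zeta'|=|\zeta|$.
\end{lemma}

\begin{proof}
By the similarity principle, the interior critical points of $u$ are isolated. Remove from the interior of $D$ the origin and the circles $\{|\zeta|=r\}$ which contain a critical point. On the remaining open dense set, $u$ immerses each circle, so the stated condition is open.

Suppose that it fails on an open subset. Every point $\zeta$ of this subset has a partner $\zeta'\neq\zeta$ with the same modulus and the same image. Choose a countable collection of pairs $(D_1,D_2)$ of disjoint small closed disks, each embedded by $u$, such that every $(\zeta,\zeta')$ lies in some $D_1\times D_2$. The points of $D_1$ with a partner in $D_2$ form a closed set. By Baire's theorem, one of these sets contains a connected open set $O$.

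On $O$, the map $\varphi=(u|_{D_2})^{-1}\circ u$ is smooth and satisfies $|\varphi(\zeta)|=|\zeta|$. The maps $du(\zeta)$ and $du(\varphi(\zeta))$ are then complex linear for the same complex structure, so $\varphi$ is holomorphic. The holomorphic function $\varphi(\zeta)/\zeta$ has modulus one, and is therefore a constant $\lambda\neq1$. The $\bJ$-disks $u$ and $u(\lambda\,\cdot)$ agree on $O$, hence everywhere by unique continuation. This contradicts the triviality of the stabilizer.
\end{proof}

Let $\cR(a,k,j,e)$ be the space of pairs $(u,s)$, where $u$ is a $\bJ$-disk of Maslov index $2a$ with stabilizer $\Z_k$, and $s\in\cs_{j,e}$ satisfies $\ev(s)=u(0)$. We do not divide by rotations here. For $a=0$ the disk is constant, and we put $k=1$ by convention.

\begin{lemma}\label{lem:trans}
For generic $\bJ$, every $\cR(a,k,j,e)$ is a manifold of dimension
\[
n+2a/k+2e-2j-2d+2 ,
\]
and it is cut out transversally if $k=1$. Moreover, the map $u\mapsto u(1)$ from $\cR(d-1,1,0,0)$ to $L$ is transverse to $\ev\colon\cd\to L$.
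\end{lemma}

\begin{proof}
For $a=0$ the space is $L\times_X\cs_{j,e}$. Let $a>0$ and $k=1$. We show that the universal moduli space is regular and that $u\mapsto(u(0),u(1))\in X\times L$ is a submersion on it.

Restrict the linearized operator to vector fields vanishing at $0$ and $1$. Let $\eta$ annihilate its image and all variations of $\bJ$. Then $\eta$ solves the adjoint equation away from $0$ and $1$. Take a point $\zeta$ as in Lemma~\ref{lem:inj} with $\frac14<|\zeta|<\frac34$. A variation of $\bJ$ supported near $(|\zeta|,u(\zeta))\in[0,1]\times X$ affects the equation only near $\zeta$. As in \cite[\S\S3.2, 3.4]{MS}, this forces $\eta(\zeta)=0$. Thus $\eta$ vanishes on an open set, and $\eta=0$ by unique continuation. The Sard--Smale theorem now gives both claims.

For $k>1$, apply the same argument to $v$, which has Maslov index $2a/k$. There are only countably many conditions on $\bJ$.
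\end{proof}

\subsection{The moduli space}
Let $\widehat L\to L$ be the covering with deck group $\Gamma$. We denote by $\overline\cm$ the space of stable maps of the following form, taken up to rotation:
\begin{itemize}
\item there is a principal component, the \emph{root}, which is a $\bJ$-disk and may be constant;
\item trees of sphere and disk bubbles are attached to the root, and the total Maslov index is $2d$;
\item there is one interior marked point, which maps to $Z$ and lies at $0\in D$ or on the bubble tree attached at $0$;
\item the total boundary loop lifts to a closed loop in $\widehat L$.
\end{itemize}
Bubbles over $0$ are $J_0$-holomorphic and bubbles over $\pp D$ are $J_1$-holomorphic. Under Gromov convergence, the total boundary loops converge uniformly after reparametrization; see~\cite{Fra}. Hence the last condition is open and closed, and $\overline\cm$ is compact.

Three subsets of $\overline\cm$ play a role.
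\begin{enumerate}
\item[$\cm$:] There are no bubbles and the root has trivial stabilizer. This is an open subset of $\cR(d,1,0,0)/S^1$, so it is an oriented manifold of dimension $n+1$.
\item[$F_1$:] The root is constant, and the only bubble is a simple sphere which is attached at $0$ and carries the marked point. Thus $F_1=L\times_X\cs_{1,d}$.
\item[$F_2$:] The root has trivial stabilizer, and the only bubble is a Maslov two disk whose boundary is nontrivial in $\Gamma$. Rotating the node to $1\in\pp D$ identifies $F_2$ with an open and closed subset of $\cR(d-1,1,0,0)\times_L\cd$.
\end{enumerate}
Both $F_1$ and $F_2$ are $n$-manifolds. All components of their elements are regular, and the matching conditions are transverse. The standard gluing theorems therefore apply, and they give the following.

\begin{proposition}\label{prop:gluing}
The subspace $\cm'=\cm\cup F_1\cup F_2$ of $\overline\cm$ is an oriented topological manifold with boundary $F_1\sqcup F_2$. On each $F_i$, the boundary orientation and the fibre product orientation differ by a sign which depends only on $i$, $n$ and $d$.
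\end{proposition}

For gluing at an interior node see \cite[Chapter~10]{MS}, and for a boundary node see \cite[\S4]{BC07}. At $F_1$ the gluing parameter is a complex number. Since rotations fix the constant root and rotate this parameter, only its modulus remains in the quotient. This is why $F_1$ has codimension one. This face and the orientations of both faces are treated in \cite[\S3.8 and Chapter~8]{FOOO}; see also \cite[\S2]{ST}. For a relative spin structure, the sign on $F_1$ would involve the value of the background class on the sphere. For a spin structure the background class is zero.

\subsection{The barycentre map}
Let $\Delta\subset\R[\Gamma]$ be the simplex of finitely supported probability measures on $\Gamma$, and let $B=\Delta/\Gamma$. The group $\Gamma$ acts on the contractible complex $\Delta$ with finite stabilizers, so $H^*(B;\Q)=H^*(\Gamma;\Q)$; see \cite[Chapter~VII]{Bro}. Choose a smooth compactly supported function $\chi\geqslant0$ on $\widehat L$ whose translates sum to one. The map
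\[
\psi\colon\widehat L\to\Delta,\qquad \psi(x)=\sum_{g\in\Gamma}\chi(g^{-1}x)\,g,
\]
is equivariant. It descends to a map $L\to B$, which we also call $\psi$ and which induces $f^*$ in rational cohomology.

Consider an element of $\overline\cm$ with root $u$, and let $\theta_1,\dots,\theta_m\in\pp D$ be the points at which bubble trees are attached. Lift the total boundary loop to $\widehat L$. Restricting this lift to the arcs of the root gives a lift $\widehat u$ of $u$ over $\pp D\setminus\{\theta_1,\dots,\theta_m\}$.

\begin{definition}
The \emph{barycentre} of the stable map is the class in $B$ of
\begin{equation}\label{eq:bar}
b=\frac1{2\pi}\int_0^{2\pi}\psi\bigl(\widehat u(e^{i\theta})\bigr)\,d\theta\ \in\Delta .
\end{equation}
\end{definition}

Changing the lift translates $b$ by an element of $\Gamma$, and rotating $u$ does not change $b$. So the barycentre is well defined. The \emph{label} of $\theta_i$ is the class in $\Gamma$ of the boundary of the tree attached there, based at $u(\theta_i)$. The following properties are immediate from \eqref{eq:bar}.
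\begin{enumerate}
\item[(B1)] The barycentre depends only on the root, the points $\theta_i$ and their labels. The labels are discrete data, and $b$ depends smoothly on $u$ and the $\theta_i$.
\item[(B2)] A point $\theta_i$ with trivial label can be forgotten.
\item[(B3)] If the root is constant with value $p$ and $m=0$, the barycentre is $\psi(p)$.
\end{enumerate}

\begin{lemma}
The map $b\colon\overline\cm\to B$ is continuous.
\end{lemma}

\begin{proof}
Take a convergent sequence in $\overline\cm$. The total boundary loops converge uniformly after reparametrization, so we can choose lifts which converge in the same sense. These stay in a compact subset of $\widehat L$, on which $\psi$ takes values in a fixed finite-dimensional face of $\Delta$. After rotation, the roots converge on $\pp D$ away from finitely many points. Hence the integrands in \eqref{eq:bar} converge almost everywhere, and the claim follows by dominated convergence.
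\end{proof}

We now turn a cohomology class of $\Gamma$ into a smooth constraint on barycentres. We call a function on $\R[\Gamma]$ \emph{polynomial} if it is polynomial on each finite-dimensional coordinate subspace.

\begin{lemma}\label{lem:Y}
Suppose that $f_*[L]\neq0$ in $H_n(\Gamma;\Q)$. Then there are an open set $U\subset\R^\ell$, a cooriented submanifold $Y\subset U$ of codimension $n$ which is closed in $U$, and a $\Gamma$-invariant polynomial map $P\colon\R[\Gamma]\to\R^\ell$ with the following properties. The maps
\[
\Phi=P\circ b\colon\overline\cm\to\R^\ell,\qquad \Phi_L=P\circ\psi\colon L\to\R^\ell
\]
take values in $U$, and the intersection number $\Phi_L\cdot Y$ is nonzero.
\end{lemma}

\begin{proof}
Choose $c\in H^n(B;\Q)$ with $\langle c,\psi_*[L]\rangle\neq0$. After subdivision, $B$ is a simplicial complex, and the compact sets $b(\overline\cm)$ and $\psi(L)$ lie in a finite subcomplex $B_0$. Embed $B_0$ in some $\R^\ell$, and let $U$ be the interior of a regular neighbourhood. By Thom's theorem, a nonzero multiple of $c|_{B_0}$ is dual to a submanifold $Y\subset U$ as in the statement.

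It remains to approximate the embedding $B_0\to U$ uniformly by an invariant polynomial map. By the Stone--Weierstrass theorem, it suffices to show that invariant polynomials separate two distinct orbits $\Gamma x,\Gamma x'\subset\Delta$. Let $q$ be the product of the coordinates which are nonzero at $x$. Only finitely many points of the two orbits satisfy $q\neq0$. Let $q'$ be a polynomial in finitely many coordinates which equals one at $x$ and vanishes at the others among these points. Then $y\mapsto\sum_{g\in\Gamma}(qq')(gy)$ is an invariant polynomial, which is positive at $x$ and zero at $x'$.
\end{proof}

\subsection{Vanishing of the fundamental class}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that $f_*[L]\neq0$, and choose $U$, $Y$ and $P$ as in Lemma~\ref{lem:Y}.
\medskip

\noindent{\bf Step 0: Outline.}
We show that $\Phi^{-1}(Y)$ is contained in $\cm'$. The intersection numbers of the faces $F_1$ and $F_2$ with $Y$ then add up to zero. The first is a nonzero multiple of the Gromov--Witten invariant, and the second vanishes by \eqref{eq:scalar}. This is a contradiction.
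\medskip

\noindent{\bf Step 1: General position.}
Consider the manifolds whose points consist of an element of $\cR(a,k,j,e)$ together with $m\geqslant0$ distinct labelled points on $\pp D$, where the labels make the boundary loop close up in $\widehat L$. There are countably many such manifolds. Formula \eqref{eq:bar} defines a smooth map $P\circ b$ on each of them.

Adding a small constant vector to $P$ preserves the conclusions of Lemma~\ref{lem:Y}. By Sard's theorem, we can choose this vector so that all these maps are transverse to $Y$, as are $\Phi_L$, $\Phi|_{F_1}$ and $\Phi|_{F_2}$. A map which is transverse to $Y$ and has rank less than $n$ everywhere misses $Y$.
\medskip

\noindent{\bf Step 2: The other strata miss $Y$.}
Take an element of $\Phi^{-1}(Y)\subset\overline\cm$. Let its root $u$ have Maslov index $2a$ and stabilizer $\Z_k$, with the convention $k=1$ if $u$ is constant. Let $m$ be the number of bubble trees attached to $\pp D$.

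In the bubble tree over $0$, take the path from the root to the marked point. Delete its constant components, replace multiple covers by the underlying simple spheres, and remove detours until the images are distinct and the two special points on each sphere are different. The result is an element $s\in\cs_{j,e}$ with $\ev(s)=u(0)$, where possibly $j=e=0$. Every bubble tree has Maslov index at least two. Hence $a+e+m\leqslant d$, and the integer
\[
\delta=d-a/k-e-m
\]
is nonnegative. If $\delta=0$, then $k=1$, each of the $m$ boundary trees has Maslov index two, and there are no nonconstant bubbles other than those in these trees and the simple spheres of $s$.

By (B1), the value of $\Phi$ is determined by a point of one of the manifolds in Step~1.

Suppose first that $u$ is nonconstant or $m\geqslant1$. Then rotations act on this manifold with finite stabilizers and preserve $P\circ b$. By Lemma~\ref{lem:trans}, the rank of $P\circ b$ is at most
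\begin{equation}\label{eq:rank}
(n+2a/k+2e-2j-2d+2)+m-1=n+1-m-2j-2\delta .
\end{equation}
This number must be at least $n$, so $j=\delta=0$ and $m\leqslant1$. If $m=0$, the element lies in $\cm$. If $m=1$, then $a=d-1\geqslant1$, and there is a single bubble tree, of Maslov index two. If its label were trivial, we could forget the point $\theta_1$ by (B2), and the rank would be at most $n-1$. So the label is nontrivial. The tree is then a single Maslov two disk, since the only other possibility is a sphere on a constant disk. The element lies in $F_2$.

Suppose now that $u$ is constant and $m=0$. The rank is at most
\[
n+2e-2j-2d+2=n+2-2j-2\delta .
\]
If $j=0$, then $\delta=d\geqslant2$ and this is less than $n$. Hence $j=1$ and $\delta=0$, and the element lies in $F_1$.
\medskip

\noindent{\bf Step 3: The boundary relation.}
The set $\Phi^{-1}(Y)$ is closed in $\overline\cm$, and by Step~2 it is a compact subset of $\cm'$. The Thom class of $Y$ thus pulls back to a compactly supported class of degree $n$ on the oriented manifold $\cm'$. The restriction of such a class to the boundary has total integral zero. By Proposition~\ref{prop:gluing},
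\begin{equation}\label{eq:boundary}
\Phi|_{F_1}\cdot Y=\pm\,\Phi|_{F_2}\cdot Y ,
\end{equation}
where both faces carry the fibre product orientation.
\medskip

\noindent{\bf Step 4: The face of spheres.}
By (B3), the map $\Phi|_{F_1}$ is the composition of $\Phi_L$ with the projection $F_1=L\times_X\cs_{1,d}\to L$. Let $p$ be one of the finitely many points of $\Phi_L^{-1}(Y)$. Since $\Phi|_{F_1}$ is transverse to $Y$, the point $p$ is a regular value of this projection, and hence of $\ev\colon\cs_{1,d}\to X$. For every other pair $(j,e)$ with $e\leqslant d$, the manifold $L\times_X\cs_{j,e}$ has dimension at most $n-2$. By Step~1, its image in $L$ misses $p$. So $p$ lies outside the limit set of the pseudocycle $\cs_{1,d}$, and its signed number of preimages is $\langle\pt,z\rangle_d$. Summing over $p$ gives
\[
\Phi|_{F_1}\cdot Y=\pm\,\langle\pt,z\rangle_d\;(\Phi_L\cdot Y)\neq0 .
\]

\noindent{\bf Step 5: The face of Maslov two bubbles.}
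Write an element of $F_2$ as $(u,v)$, with $u\in\cR(d-1,1,0,0)$ and $v\in\cd$. Its label $g\neq1$ is the inverse of the class of $u|_{\pp D}$ in $\Gamma$. By (B1), the value $\Phi(u,v)$ therefore depends only on $u$.

Fix a root $u$ which occurs in the finite set $F_2\cap\Phi^{-1}(Y)$. The points of this set with root $u$ correspond to all the disks $v\in\cd$ with $\ev(v)=u(1)$ whose boundary class maps to $g$. At each of these points $\Phi|_{F_2}$ has rank $n$. The projection $(u,v)\mapsto u$ is thus a local diffeomorphism there, and so $v$ is a regular point of $\ev\colon\cd\to L$. The sign of $(u,v)$ as an intersection point is the local degree of $\ev$ at $v$, multiplied by a sign which depends only on $u$. The root $u$ therefore contributes
\[
\pm\sum_{\gamma\,\mapsto\,g}W_\gamma ,
\]
which is zero by \eqref{eq:scalar}. Hence $\Phi|_{F_2}\cdot Y=0$.

Steps 4 and 5 contradict \eqref{eq:boundary}, so $f_*[L]=0$. The statement about $\|L\|$ follows from Lemma~\ref{lem:norm} below.
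\end{proof}

\begin{remark}
For a torus such as the Oakley--Usher torus in $Q^3$, one can run the argument with $\pi$ in place of $\Gamma_L$. Steps 1--4 go through, and Step 5 does not. Equation \eqref{eq:boundary} then expresses the Gromov--Witten invariant in terms of the coefficients of the superpotential. This is in the spirit of Tonkonog's formula for quantum periods~\cite{Ton}.
\end{remark}

\section{Topological consequences}\label{sec:top}

\subsection{Simplicial volume and essential Lagrangians}

\begin{lemma}\label{lem:norm}
Let $L$ be a closed connected oriented $n$-manifold and let $K\subset\pi_1(L)$ be a virtually abelian normal subgroup. If $[L]$ maps to zero in $H_n(\pi_1(L)/K;\Q)$, then $\|L\|=0$.
\end{lemma}

\begin{proof}
The group $K$ is amenable. By Gromov's mapping theorem \cite[\S3.1]{Gro}, a map which is surjective on fundamental groups and has amenable kernel preserves the $\ell^1$-seminorm on real homology. Apply this to $L\to B(\pi_1(L)/K)$.
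\end{proof}

\begin{corollary}\label{cor:top}
Let $L$ be as in Theorem~\ref{thm:A} or Theorem~\ref{thm:C}.
\begin{enumerate}
\item If $L$ is rationally essential, then $N_L=2$ and $\pi_1(L)$ contains an element of infinite order whose centralizer has finite index.
\item Let $M$ be a closed oriented aspherical $n$-manifold such that every nontrivial element of $\pi_1(M)$ has infinite conjugacy class. Then every map $L\to M$ has degree zero.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Dividing by a finite normal subgroup does not change rational homology. Hence $K_L$ is infinite. Being finitely generated and virtually abelian, it contains an element of infinite order. Both claims now follow from Lemma~\ref{lem:K}.

(2) Let $h\colon L\to M$ have nonzero degree. The image of $\pi_1(L)$ then has finite index in $\pi_1(M)$. The elements of $h_*(K_L)$ have finite conjugacy classes in this image, hence in $\pi_1(M)$, and so they are trivial. As $M$ is aspherical, $h$ factors up to homotopy through $f$. This contradicts $f_*[L]=0$.
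\end{proof}

Part (2) applies to negatively curved manifolds, to locally symmetric spaces of noncompact type, to three-manifolds with Sol geometry, and to products of these.

\subsection{Dimension three and real Fano varieties}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We use the standard facts about three-manifolds collected in~\cite{AFW}. The manifold $L$ is parallelizable, and hence spin. By the prime decomposition and Perelman's theorem, either $L$ is as in (1), or $L=M\#L'$ with $M$ aspherical. Manifolds as in (1) are not aspherical, so the two cases of the theorem exclude each other.

Suppose that $L=M\#L'$ with $M$ aspherical. The collapsing map $L\to M$ has degree one, so $L$ is rationally essential. By Corollary~\ref{cor:top}, we have $N_L=2$, and some element of infinite order in $\pi_1(M)*\pi_1(L')$ has finite conjugacy class. In a free product of an infinite group and a nontrivial group, all nontrivial conjugacy classes are infinite. Hence $L'$ is simply connected, and $L=M$.

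A finite cover of $L$ has a central infinite cyclic subgroup in its fundamental group. It is Seifert fibred by the theorem of Casson--Jungreis and Gabai~\cite{CJ,Gab}. Finally, a closed orientable aspherical three-manifold which is finitely covered by a Seifert manifold is itself Seifert fibred.
\end{proof}

\begin{corollary}\label{cor:real}
Let $X$ be a smooth Fano variety over $\R$ and let $L$ be a connected component of $X(\R)$.
\begin{enumerate}
\item If $L$ is spin, then $\|L\|=0$. If moreover the Fano index of $X$ is at least three, then $L$ is not rationally essential.
\item If $\dim X=3$ and $L$ is orientable, then $L$ is one of the manifolds in Theorem~\ref{thm:B}.
\end{enumerate}
\end{corollary}

\begin{proof}
By averaging, there is a K\"ahler form in the class $c_1$ for which complex conjugation is antisymplectic. Then $L$ is Lagrangian. A disk $u$ with boundary on $L$ and its conjugate glue to a sphere $A$ with $c_1(A)=\mu(u)$ and $\omega(A)=2\omega(u)$. So $L$ is monotone and $N_L$ is divisible by the Fano index. Now apply Theorem~\ref{thm:A}, Corollary~\ref{cor:top} and Theorem~\ref{thm:B}.
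\end{proof}

\subsection{The role of the hypotheses}
Monotonicity of $L$ was used only to bound areas and to ensure that nonconstant disks have positive Maslov index. This gives the following statement, which is analogous to the main result of~\cite{MW} for Sol torus bundles.

\begin{proposition}\label{prop:nonmon}
Let $X$ be a closed monotone symplectic manifold satisfying \eqref{eq:U}, and let $E$ be the area of the spheres of Chern number $d$. Let $L\subset X$ be any spin Lagrangian with $\|L\|>0$. For every compatible $J$, the Lagrangian $L$ bounds a nonconstant $J$-holomorphic disk of area at most $E$ and Maslov index at most zero.
\end{proposition}

\begin{proof}
Suppose that there is no such disk for some $J$. Holomorphic spheres have positive Chern number. By Gromov compactness, there is then no such $\bJ$-disk for any path $\bJ$ close enough to the constant path $J$. We make all choices in this neighbourhood and consider only curves of area at most $E$.

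The space $\cd$ is again a compact manifold, and it splits into finitely many pieces according to the area $\alpha$. Let $W^\alpha_\gamma$ be the corresponding degrees, and let $K$ be generated by all $\gamma\neq1$ for which some $W^\alpha_\gamma$ is nonzero. The proof of Lemma~\ref{lem:K} shows that $K$ is normal and virtually abelian.

Define $\overline\cm$ using the group $\pi/K$ and stable maps of Maslov index $2d$ and area exactly $E$. Steps 1--4 above are unchanged. In Step~5, the root determines the area $\alpha$ of the bubble, so it contributes $\pm\sum_{\gamma\mapsto g}W^\alpha_\gamma=0$. Hence $[L]$ vanishes in $H_n(\pi/K;\Q)$, and $\|L\|=0$ by Lemma~\ref{lem:norm}. This is a contradiction.
\end{proof}

\begin{remark}\label{rk:sharp}
The following examples mark the limits of Theorems~\ref{thm:A} and~\ref{thm:B}.
\begin{enumerate}
\item \emph{Monotonicity is needed.} Ekholm, Eliashberg, Murphy and Smith~\cite{EEMS} proved that $M\#(S^1\times S^2)$ has a Lagrangian embedding in $\C^3$ for every closed orientable three-manifold $M$. After rescaling, it embeds in $Q^3$. Its simplicial volume is positive if $M$ is hyperbolic.
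\item \emph{Orientability is needed.} The blow-up of $\CP^2$ at two real points is Fano. Its real locus is a connected sum of three copies of $\RP^2$, which is hyperbolic.
\item \emph{Rational coefficients are needed.} For $\RP^3\subset\CP^3$ we have $N_L=4$ and $\Gamma_L=\Z_2$, and $f_*[L]$ generates $H_3(\Z_2;\Z)$.
\item \emph{The quotient by $K_L$ is needed,} since tori are rationally essential. For the Oakley--Usher torus in $Q^3$, the five monomials of the superpotential computed in \cite[Theorem~B]{BP2} generate the fundamental group, so that $\Gamma_L$ is trivial.
\end{enumerate}
We do not know whether \emph{spin} can be weakened to \emph{orientable} for $n\geqslant4$. We also do not determine which of the manifolds allowed by Theorem~\ref{thm:B} occur in a given Fano threefold.
\end{remark}

\end{document}
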